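\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Generalized torsion elements of higher rank lattices]{Generalized torsion elements and invariant partial orders of higher rank lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 22E40; Secondary 06F15, 20F60, 43A85}

\begin{abstract}
By a theorem of Margulis, a non-central conjugacy class in an irreducible lattice of higher rank generates a subgroup of finite index.
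We show that it does so without the use of inverses: every non-trivial element of the lattice is a generalized torsion element.
Equivalently, the lattice has no bi-invariant partial order other than equality.
This solves a problem of Morris, for uniform and non-uniform lattices alike.
The main step is a Liouville theorem for monotone harmonic functions on symmetric spaces.
\end{abstract}

\maketitle

\section{Introduction}

A partial order $\le$ on a group $\Gamma$ is \textit{bi-invariant\/} if it is preserved by all left and right translations.
It is \textit{trivial\/} if it is the equality relation.
An element $\gamma\ne 1$ is a \textit{generalized torsion element\/} if the semigroup generated by its conjugacy class contains $1$.

One generalized torsion element prevents a group from having a bi-invariant total order.
Motegi and Teragaito \cite{MT} found such elements in many $3$--manifold groups.
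To exclude all non-trivial bi-invariant partial orders, one has to show that \textit{every\/} non-trivial element is a generalized torsion element (Lemma~\ref{lem:equiv}).

We study this question for lattices.
Let $G$ be a connected semisimple real Lie group with finite center and no compact factors.
By a \textit{higher rank lattice\/} we mean an irreducible lattice in such a group of real rank at least two.
Morris \cite{Mo} discusses four versions of the existence problem for invariant orders on these lattices: the order may be total or partial, and invariant on one side or on both sides.
Any element of infinite order defines a left-invariant partial order.
Deroin and Hurtado \cite{DH} proved that there is no left-invariant total order, and in particular there is no bi-invariant one.
The remaining version is the following.

\begin{problem}[see \cite{Mo}]\label{prob}
Is every bi-invariant partial order on a higher rank lattice trivial?
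Equivalently, is every non-empty conjugation-invariant subsemigroup of the lattice a subgroup?
\end{problem}

Several known results point to a positive answer.
Witte \cite{W} proved the analogous statement for special linear groups over fields, for orthogonal and symplectic groups over fields of characteristic zero, and for connected semisimple Lie groups with finite center.
For the lattices themselves, the normal subgroup theorem of Margulis \cite{Ma} describes the conjugation-invariant subgroups.
Avni and Meiri \cite{AM} obtained quantitative forms of it for certain lattices, in terms of products of conjugates of an element and of its inverse.
Burger and Monod \cite{BM1,BM2} showed that a higher rank lattice has no non-zero homogeneous quasimorphism.
This excludes the orders which come from quasimorphisms, but a bi-invariant partial order need not arise in that way.

We solve Problem~\ref{prob}.

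\begin{theorem}\label{thm:main}
Every non-trivial element of a higher rank lattice is a generalized torsion element.
\end{theorem}

The lattice may be uniform or non-uniform, and $G$ may have factors of rank one.
We know of no earlier proof for any uniform lattice.
The theorem extends the normal subgroup theorem, which is used in its proof, to semigroups.

\begin{corollary}\label{cor:semigroup}
Let $\Gamma$ be a higher rank lattice.
\begin{enumerate}
\item Every bi-invariant partial order on $\Gamma$ is trivial.
\item Every non-empty conjugation-invariant subsemigroup of $\Gamma$ is either a finite central subgroup or a normal subgroup of finite index.
\item If $\Gamma$ acts by automorphisms on a partially ordered set, and $\gamma\in\Gamma$ satisfies $\gamma y\ge y$ for all $y$, then $\gamma$ acts trivially.
\end{enumerate}
\end{corollary}

It also shows that generalized torsion detects the rank.

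\begin{corollary}\label{cor:rank}
Let $\Gamma$ be an irreducible lattice in a non-trivial connected semisimple Lie group $G$ with finite center and no compact factors.
Then all non-trivial elements of $\Gamma$ are generalized torsion elements if and only if $G$ has real rank at least two.
\end{corollary}

One step of our proof follows the way in which generalized torsion is produced in \cite{MT} for the Klein bottle and for torus bundles of negative trace.
There one multiplies conjugates of an element of an abelian subgroup, chosen in the normalizer so that their exponents add up to zero.
In Section~\ref{sec:Lie} we do this in $G$, with the Weyl group in place of the monodromy.
These conjugating elements need not lie in $\Gamma$, and the rest of the paper carries the obstruction over from $G$ to $\Gamma$.
Section~\ref{sec:harm} turns it into a Liouville theorem for monotone harmonic functions (Theorem~\ref{thm:Liouville}).
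Section~\ref{sec:lattice} constructs such a function from a non-trivial order (Theorem~\ref{thm:exist}).
These two theorems give Theorem~\ref{thm:main}.
Section~\ref{sec:other} treats lattices of rank one and the role of the other hypotheses.

\section{Preliminaries}

We write $g^h=h^{-1}gh$.
The following equivalence is well known.

\begin{lemma}\label{lem:equiv}
For a group $\Gamma$, the following are equivalent.
\begin{enumerate}
\item Every non-trivial element is a generalized torsion element.
\item Every non-empty conjugation-invariant subsemigroup is a subgroup.
\item Every bi-invariant partial order is trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
If $g\ne1$ and $g^{h_1}\cdots g^{h_n}=1$, then conjugating by $h_1^{-1}$ expresses $g^{-1}$ as a product of conjugates of $g$.
Thus (1) implies (2).
For a bi-invariant partial order, $\{g: g>1\}$ is a conjugation-invariant subsemigroup which misses $1$, so (2) implies (3).
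Suppose that $g\ne 1$ is not a generalized torsion element, and let $P$ be the monoid generated by its conjugates.
Then $P\cap P^{-1}=\{1\}$, so the rule $x\le y\iff yx^{-1}\in P$ defines a non-trivial bi-invariant partial order.
Thus (3) implies (1).
\end{proof}

It is enough to prove Theorem~\ref{thm:main} when $G$ has trivial center.
Indeed, if a product of conjugates of $\gamma$ is central in $G$, then some power of this product is $1$.
So, until the end of the proof of Theorem~\ref{thm:main}, we assume that $G$ has trivial center and that $\Gamma<G$ is a higher rank lattice.
Subgroups of finite index in $\Gamma$ are again higher rank lattices.

Fix an Iwasawa decomposition $G=KAN$.
Let $M$ be the centralizer of $A$ in $K$, let $B=MAN$, and let $\Delta$ be the set of simple restricted roots.
The Haar probability measure of $K$ is written $m_K$ or $dk$, and $\nu$ is its image in $G/B$.
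Let $|g|$ be the distance from $K$ to $gK$ in the symmetric space $G/K$.
Put $X=\Gamma\backslash G$, with its invariant probability measure $dx$, and let $L^2_0(X)$ be the space of functions of mean zero in $L^2(X)$.
All functions are real-valued, and we regard functions on $X$ as functions on $G$.

Choose a smooth, symmetric, $K$--bi-invariant probability density $\kappa$ on $G$ which is positive at $1$ and supported in $\{|h|\le 1\}$.
Define
\[
\cA_hu(g)=\int_K u(gkh)\,dk,\qquad
\cA u(g)=\int_G u(gh)\kappa(h)\,dh=\int_G\cA_hu(g)\kappa(h)\,dh.
\]
These operators commute on right $K$--invariant functions, because $(G,K)$ is a Gelfand pair.

We will use the following known facts about $\Gamma$.

\begin{theorem}\label{thm:known}
\begin{enumerate}
\item \textup{(Margulis \cite{Ma})} Every non-trivial normal subgroup of $\Gamma$ has finite index.
\item \textup{(Lubotzky, Mozes and Raghunathan \cite{LMR})} The group $\Gamma$ has a finite symmetric generating set $S$, and there is $\Lambda\ge1$ such that the word length satisfies $|\gamma|_S\le\Lambda(|\gamma|+1)$ for all $\gamma\in\Gamma$.
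\item \textup{(Howe and Moore; see \cite[Section 2.2]{Z})} Right translation by any non-trivial element of $A$ is mixing on $X$.
\item \textup{(\cite{BC}, \cite[Appendix G.4]{BHV})} The representation of $G$ on $L^2_0(X)$ has no almost invariant vectors. Hence the norm $\rho_0$ of $\cA$ on $L^2_0(X)$ is less than $1$.
\item \textup{(Furstenberg; see \cite[Section 4.3]{Z})} If $\Gamma$ acts by affine homeomorphisms on a non-empty compact convex metrizable subset $\cZ$ of a locally convex space, then there is a $\Gamma$--equivariant Borel map to $\cZ$ from a $\Gamma$--invariant conull Borel subset of $G/B$.
\end{enumerate}
\end{theorem}

\section{Semisimple Lie groups}\label{sec:Lie}

This section provides the product of conjugates on which the proof rests.
The statement also follows from \cite{W}.
We prove it by the cancellation of exponents used in \cite[Lemma 2.1 and Theorem 4.4]{MT}.

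\begin{theorem}\label{thm:Lie}
Let $\Sigma$ be a closed submonoid of $G$ which is Zariski dense and invariant under conjugation by $G$.
Then $\Sigma=G$.
\end{theorem}

\begin{proof}
By a theorem of Benoist--Labourie and Prasad (see \cite[Chapter 6]{BQ}), a Zariski dense subsemigroup of $G$ contains a conjugate of an element $g=m\exp H$, where $m\in M$ and $H$ lies in the open Weyl chamber.
Thus we have such an element $g\in\Sigma$.

Let $k_1=1,k_2,\dots,k_n\in K$ represent the elements of the Weyl group.
They normalize $M$ and $A$, and $M$ commutes with $A$.
Hence
\[
g^{k_1}g^{k_2}\cdots g^{k_n}=m'\exp\Bigl(\sum_{i=1}^n\mathrm{Ad}(k_i^{-1})H\Bigr)
\]
for some $m'\in M$.
The exponent is fixed by the Weyl group, so it is zero, and $m'\in\Sigma$.
Since $M$ is compact, $m'^{-1}$ is a limit of positive powers of $m'$.
Therefore $g^{-1}=g^{k_2}\cdots g^{k_n}m'^{-1}\in\Sigma$.

So the closed normal subgroup $\Sigma\cap\Sigma^{-1}$ contains $g$.
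It is a product of simple factors of $G$, and $g$ projects non-trivially to every factor.
Hence it is $G$.
\end{proof}

\section{Harmonic functions}\label{sec:harm}

Our aim in this section is a Liouville theorem.
We need some definitions to state it.

A continuous homomorphism $\chi\colon B\to\R$ vanishes on $M$ and $N$.
Extend it to a smooth function on $G$ by $\chi(kan)=\chi(a)$.
Then $\chi(kgb)=\chi(g)+\chi(b)$ for $k\in K$ and $b\in B$, and $\chi(g)=O(|g|)$.
Put
\[
\ell_\chi(g)=\int_K\chi(gk)\,dk,\qquad \lambda_\chi=\int_G\ell_\chi(h)\kappa(h)\,dh.
\]
We call a continuous function $\varphi$ on $G$ \textit{harmonic with drift $\chi$\/} if
\begin{equation}\label{eq:harm}
\cA_h\varphi=\varphi+\ell_\chi(h)\qquad\text{for all }h\in G.
\end{equation}
Such a function is right $K$--invariant and satisfies $\cA\varphi=\varphi+\lambda_\chi$.
The function $\ell_\chi$ is an example, as one sees by writing $hk'\in KB$ in $\iint\chi(gkhk')\,dk\,dk'$.

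Fix $r>0$ with $\int_G(1+|g|)^2e^{-r|g|}\,dg<\infty$.
Let $\cE$ be the space of harmonic functions $\varphi$, with arbitrary drift, such that
\[
\varphi(1)=0,\qquad \|\varphi\|^2=\int_G\varphi(g)^2e^{-r|g|}\,dg<\infty.
\]
By Lemma~\ref{lem:Hilbert} below, $\cE$ is a separable Hilbert space.
The group $G$ acts from the right on $\cE$ and on $L^2(X;\cE)$ by
\[
(\varphi\cdot g)(h)=\varphi(gh)-\varphi(g),\qquad (\Phi\cdot g)_x=\Phi_{xg^{-1}}\cdot g.
\]

For $P\subset G$, a function $\varphi$ is \textit{$P$--increasing\/} if $\varphi(qg)\ge\varphi(g)$ for all $q\in P$ and $g\in G$.
Suppose that $P$ is a conjugation-invariant submonoid of $\Gamma$.
For $x=\Gamma g$, the monoid $P_x=g^{-1}Pg$ is well defined.
If $\varphi$ is $P_x$--increasing, then $\varphi\cdot h$ is $P_{xh}$--increasing.
Let $\cK(\Gamma,P)$ be the set of $\Phi\in L^2(X;\cE)$ such that
\[
\Phi_x\text{ is $P_x$--increasing for almost every $x$},\qquad\text{and}\qquad \sup_{g\in G}\|\Phi\cdot g\|<\infty .
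\]

\begin{theorem}\label{thm:Liouville}
Let $P$ be a conjugation-invariant submonoid of $\Gamma$ which is Zariski dense in $G$.
Then $\cK(\Gamma,P)=\{0\}$.
\end{theorem}

The proof removes the dependence of $\Phi_x$ on $x$, one simple root at a time, until Theorem~\ref{thm:Lie} applies.
Each step takes a limit along a singular element of $A$, a device which comes from the proof of Margulis' factor theorem \cite[Chapter IV]{Ma}.

We first recall the Poisson representation of harmonic functions with zero drift.
These are the functions on $G/K$ killed by all invariant differential operators without constant term.

\begin{theorem}[Oshima and Sekiguchi \cite{OS}; see also \cite{BS}]\label{thm:OS}
Let $\psi$ be harmonic with zero drift, and suppose that $|\psi(g)|\le Ce^{C|g|}$ for some $C$.
Then there is a unique continuous linear functional $\tau$ on the space of smooth measures on $G/B$ such that $\psi(g)=\tau(g\nu)$ for all $g\in G$.
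\end{theorem}

\subsection{Boundary values}

\begin{lemma}\label{lem:Hilbert}
The drift $\chi$ of $\varphi\in\cE$ is unique.
For any norm on the finite-dimensional space of drifts, there is a constant $C$ with
\[
|\chi|\le C\|\varphi\|,\qquad |\varphi(g)|\le Ce^{r|g|/2}\|\varphi\|.
\]
The space $\cE$ is a separable Hilbert space.
The actions of $G$ on $\cE$ and on $L^2(X;\cE)$ are strongly continuous actions by bounded operators.
\end{lemma}

\begin{proof}
Suppose that $\ell_\chi=0$.
For fixed $g$, the function $h\mapsto\chi(gh)-\chi(h)$ descends to $G/B$, and its integral against $h'\nu$ is $\ell_\chi(gh')-\ell_\chi(h')=0$ for all $h'$.
It vanishes by the uniqueness in Theorem~\ref{thm:OS}, so $\chi=0$.
Thus $\chi\mapsto\ell_\chi$ is injective.

For $\varphi\in\cE$, equation (\ref{eq:harm}) gives $\ell_\chi(h)=\int_K\varphi(kh)\,dk$.
So $\chi$ is unique and $\|\ell_\chi\|\le\|\varphi\|$, which proves the first inequality.
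The second follows from $\varphi=\cA\varphi-\lambda_\chi$ and the Cauchy--Schwarz inequality.
Hence a Cauchy sequence in $\cE$ converges locally uniformly, and its drifts converge.
So $\cE$ is closed in $L^2(G,e^{-r|g|}dg)$.
The last assertion follows from the second inequality and the same properties of left translations on this weighted space.
\end{proof}

For a Lie group $L$, let $\cD(L)$ be the space of smooth compactly supported signed measures on $L$, and let $\cD_0(L)$ consist of those of total mass zero.
A \textit{distribution\/} is a continuous linear functional on $\cD(G)$.
The point mass at $g$ is written $\delta_g$.

\begin{lemma}\label{lem:T}
For $\varphi\in\cE$ with drift $\chi$, there is a unique distribution $T_\varphi$ such that
\begin{equation}\label{eq:T}
T_\varphi(\eta*\delta_b)=T_\varphi(\eta)+\chi(b)\eta(G),\qquad
T_\varphi(\eta*m_K)=\int\varphi\,d\eta
\end{equation}
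for $\eta\in\cD(G)$ and $b\in B$.
For each $\eta$, the map $\varphi\mapsto T_\varphi(\eta)$ is a bounded linear functional on $\cE$.
Moreover, $T_{\varphi\cdot g}(\zeta)=T_\varphi(\delta_g*\zeta)$ for $\zeta\in\cD_0(G)$.
\end{lemma}

\begin{proof}
Let $\tau_\varphi$ be the functional which Theorem~\ref{thm:OS} assigns to $\varphi-\ell_\chi$, and let $\pi\colon G\to G/B$ be the projection.
Then
\[
T_\varphi(\eta)=\tau_\varphi(\pi_*\eta)+\int\chi\,d\eta
\]
satisfies (\ref{eq:T}).
The difference of two solutions is right $B$--invariant.
So it has the form $\tau\circ\pi_*$, where $\tau(g\nu)=0$ for all $g$, and hence it is zero.
Uniqueness gives linearity in $\varphi$, and also the formula $T_{\varphi\cdot g}(\eta)=T_\varphi(\delta_g*\eta)-\varphi(g)\eta(G)$.

For $j\ge1$, let $\cE_j$ be the set of $\varphi\in\cE$ such that $|\tau_\varphi(u\nu)|\le j\|u\|_{C^j}$ for all $u\in C^\infty(G/B)$.
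These sets are convex and symmetric, and they cover $\cE$ because $G/B$ is compact.
They are closed: if $\varphi_n\in\cE_j$ tends to $\varphi$, then the $\tau_{\varphi_n}$ have a weak-$*$ cluster point with the same bound, and this is $\tau_\varphi$ by Lemma~\ref{lem:Hilbert} and uniqueness.
By Baire's theorem, some $\cE_j$ contains a ball about $0$.
This proves the boundedness.
\end{proof}

For each $\alpha\in\Delta$, choose $H_\alpha$ in the Lie algebra of $A$ with $\alpha(H_\alpha)=0$ and $\beta(H_\alpha)>0$ for all $\beta\in\Delta\setminus\{\alpha\}$.
Put $a_\alpha=\exp H_\alpha$.
Since the rank is at least two, $a_\alpha\ne1$.
Let $L_\alpha$ be the centralizer of $H_\alpha$ in $G$.
Let $N_\alpha$ and $V_\alpha$ be the unipotent subgroups given by the positive and the negative eigenvalues of $\mathrm{ad}\,H_\alpha$, respectively.
We use the following standard properties.
\begin{itemize}
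\item $N_\alpha$ lies in $N$ and is normalized by $L_\alpha$.
\item $a_\alpha^jva_\alpha^{-j}\to1$ as $j\to\infty$, uniformly for $v$ in compact subsets of $V_\alpha$.
\item Multiplication $V_\alpha\times L_\alpha\times N_\alpha\to G$ is a diffeomorphism onto an open conull set.
\item The subgroups $L_\alpha$ $(\alpha\in\Delta)$ generate $G$.
\end{itemize}

\begin{lemma}\label{lem:separate}
The functionals $\varphi\mapsto T_\varphi(\eta*\theta)$, where $\eta\in\cD(G)$, $\theta\in\cD_0(L_\alpha)$ and $\alpha\in\Delta$, separate the points of $\cE$.
\end{lemma}

\begin{proof}
Suppose that they all vanish at $\varphi$.
Letting $\theta$ approximate $\delta_l-\delta_1$, we see that $T_\varphi$ is invariant under right translation by each $l\in L_\alpha$.
So it is invariant under $G$, and is therefore a multiple of $\eta\mapsto\eta(G)$.
By (\ref{eq:T}), $\varphi$ is constant, so $\varphi=0$.
\end{proof}

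For $\Phi\in L^2(X;\cE)$ and $\eta\in\cD(G)$, let $T_\Phi(\eta)\in L^2(X)$ be the function $x\mapsto T_{\Phi_x}(\eta)$.
The operator $\Phi\mapsto T_\Phi(\eta)$ is bounded.
Define isometries of $L^2(X)$ by $U(g)u(x)=u(xg^{-1})$.
Then $U(gh)=U(h)U(g)$, and Lemma~\ref{lem:T} gives
\begin{equation}\label{eq:equiv}
T_{\Phi\cdot g}(\zeta)=U(g)\,T_\Phi(\delta_g*\zeta)\qquad(\zeta\in\cD_0(G)).
\end{equation}

The next lemma says that differences of the boundary values along $L_\alpha$ are bounded functions.

\begin{lemma}\label{lem:bounded}
Suppose that $\sup_g\|\Phi\cdot g\|<\infty$, and let $\theta\in\cD_0(L_\alpha)$.
Then there is a bounded measurable map $f\colon G\to L^2(X)$ such that
\[
T_\Phi(\eta*\theta)=\int_G f\,d\eta\qquad\text{for all }\eta\in\cD(G).
\]
If $b=a_\alpha$ or $b\in N_\alpha$, then $f(gb)=f(g)$ for almost every $g$.
\end{lemma}

\begin{proof}
Write $a=a_\alpha$.
Take probability measures $\rho\in\cD(V_\alpha)$ and $\rho'\in\cD(N_\alpha)$.
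Then $\zeta=\rho*\theta*\rho'$ belongs to $\cD_0(G)$.
By (\ref{eq:equiv}), there is $C$ with $\|T_\Phi(\delta_g*\zeta)\|_{L^2(X)}\le C$ for all $g$.

Put $\rho_j=\delta_{a^j}*\rho*\delta_{a^{-j}}$.
The element $a$ commutes with $L_\alpha$.
By (\ref{eq:T}), the value of $T_\Phi$ on a measure of mass zero is unchanged by right translation by $B$.
Therefore
\[
T_\Phi(\eta*\rho_j*\theta)=T_\Phi(\eta*\delta_{a^j}*\rho*\theta)
=T_\Phi(\eta*\delta_{a^j}*\zeta)=\int_GT_\Phi(\delta_{ga^j}*\zeta)\,d\eta(g).
\]
The norm of the right side is at most $C$ times the total variation of $\eta$.
Since $\eta*\rho_j\to\eta$ in $\cD(G)$, the same bound holds for $T_\Phi(\eta*\theta)$.
So $\eta\mapsto T_\Phi(\eta*\theta)$ extends to a bounded operator from $L^1(G)$ to the separable Hilbert space $L^2(X)$.
Any such operator is integration against a bounded measurable map $f$.

We have $T_\Phi(\eta*\delta_a*\theta)=T_\Phi(\eta*\theta*\delta_a)=T_\Phi(\eta*\theta)$.
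For $n\in N_\alpha$, since drifts vanish on $N$, we have
\[
T_\Phi(\eta*\delta_n*\theta)=\int_{L_\alpha}T_\Phi(\eta*\delta_l*\delta_{l^{-1}nl})\,d\theta(l)=T_\Phi(\eta*\theta).
\]
These identities give the invariance of $f$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Liouville}}

For $\Phi\in\cK(\Gamma,P)$, let $I(\Phi)$ be the set of $\alpha\in\Delta$ such that $T_\Phi(\eta*\theta)$ is a constant function on $X$ for all $\eta\in\cD(G)$ and $\theta\in\cD_0(L_\alpha)$.
Suppose that the theorem fails, and choose a non-zero $\Phi\in\cK(\Gamma,P)$ for which $I(\Phi)$ has the largest cardinality.

\medskip

\textbf{Case 1.} $I(\Phi)=\Delta$.

Put $\varphi=\int_X\Phi_x\,dx$.
Each functional in Lemma~\ref{lem:separate} vanishes at $\Phi_x-\varphi$ for almost every $x$.
Since $\cE$ is a separable Hilbert space, countably many of them separate points.
Hence $\Phi_x=\varphi$ almost everywhere.
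So $\varphi$ is $g^{-1}Pg$--increasing for almost every $g\in G$, and then for every $g$ by continuity.
The set
\[
\Sigma=\{q\in G:\varphi(q^gh)\ge\varphi(h)\text{ for all }g,h\in G\}
\]
is thus a closed conjugation-invariant submonoid of $G$ which contains $P$.
By Theorem~\ref{thm:Lie}, $\Sigma=G$.
Hence $\varphi$ is constant and $\Phi=0$, a contradiction.

\medskip

\textbf{Case 2.} There is $\alpha\in\Delta\setminus I(\Phi)$.

Write $a=a_\alpha$ and $C_0=\sup_g\|\Phi\cdot g\|$.
Let $\cK_0$ be the set of $\Psi\in\cK(\Gamma,P)$ with $\sup_g\|\Psi\cdot g\|\le C_0$.
It is convex and bounded, and it is closed by Lemma~\ref{lem:Hilbert}.
So it is weakly compact.
It is preserved by $G$, and by multiplication by measurable functions $X\to[0,1]$.

Fix a measurable $w\colon X\to[0,1]$ and a probability measure $\omega\in\cD(G)$.
The elements
\[
\Psi_j=\int_G(w\Phi)\cdot(ga^j)\,d\omega(g)\qquad(j\ge1)
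\]
lie in $\cK_0$.
Let $\Psi\in\cK_0$ be the weak limit of a subsequence.

Let $\beta\in\Delta$ and $\theta\in\cD_0(L_\beta)$, and let $f$ be given by Lemma~\ref{lem:bounded} for $\Phi$ and $\theta$.
Put
\[
\hat f(h)=\int_GU(g)\bigl(wf(gh)\bigr)\,d\omega(g).
\]
The map $\hat f\colon G\to L^2(X)$ is bounded.
It is norm continuous, because translations are continuous in $L^1_{\mathrm{loc}}(G;L^2(X))$.
By (\ref{eq:equiv}) and Fubini's theorem,
\begin{equation}\label{eq:Psi}
T_{\Psi_j}(\eta*\theta)=\int_GU(a^j)\hat f(a^jh)\,d\eta(h).
\end{equation}

\begin{claim}\label{cl:old}
$I(\Phi)\subset I(\Psi)$.
\end{claim}

\begin{proof}
If $\beta\in I(\Phi)$, then almost every value of $f$ is a constant function on $X$.
So, for $u\in L^2_0(X)$ and all $h\in G$,
\[
\bigl|\langle U(a^j)\hat f(a^jh),u\rangle\bigr|
\le\|f\|_\infty\int_G\bigl|\langle U(a^j)U(g)w,u\rangle\bigr|\,d\omega(g).
\]
The right side tends to $0$ by Theorem~\ref{thm:known}(3) and dominated convergence.
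By (\ref{eq:Psi}), $T_\Psi(\eta*\theta)$ is orthogonal to $L^2_0(X)$, so it is constant.
\end{proof}

\begin{claim}\label{cl:new}
Let $\beta=\alpha$, and write $l(h)=l$ for $h=vln\in V_\alpha L_\alpha N_\alpha$.
Then $T_\Psi(\eta*\theta)$ is the constant function with value
\[
\int_G\langle\hat f(l(h)),1\rangle\,d\eta(h).
\]
In particular, $\alpha\in I(\Psi)$.
\end{claim}

\begin{proof}
By Lemma~\ref{lem:bounded}, $\hat f$ is right invariant under $a$ and $N_\alpha$.
Hence
\[
\hat f(a^jvln)=\hat f(a^jva^{-j}l)\longrightarrow\hat f(l)
\]
in norm.
By Theorem~\ref{thm:known}(3), $U(a^j)\hat f(a^jvln)$ tends weakly to the constant $\langle\hat f(l),1\rangle$.
Now apply dominated convergence in (\ref{eq:Psi}).
\end{proof}

By the two claims, $I(\Psi)$ is strictly larger than $I(\Phi)$.
Our choice of $\Phi$ forces $\Psi=0$.
So, for $\theta\in\cD_0(L_\alpha)$, the integral in Claim~\ref{cl:new} vanishes for all $\eta$.
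Its integrand is continuous on $V_\alpha L_\alpha N_\alpha$, and hence vanishes at $h=1$.
This means that
\[
0=\langle\hat f(1),1\rangle=\langle T_\Phi(\omega*\theta),w\rangle.
\]
Here $w$ and $\omega$ were arbitrary, and probability measures span $\cD(G)$.
Therefore $T_\Phi(\eta*\theta)=0$ for all $\eta\in\cD(G)$ and $\theta\in\cD_0(L_\alpha)$.
Thus $\alpha\in I(\Phi)$, a contradiction.
This proves Theorem~\ref{thm:Liouville}.

\section{Higher rank lattices}\label{sec:lattice}

In view of Theorem~\ref{thm:Liouville}, Theorem~\ref{thm:main} is reduced to the following.

\begin{theorem}\label{thm:exist}
Suppose that some non-trivial element of $\Gamma$ is not a generalized torsion element.
Then there are a subgroup $\Gamma_0$ of finite index and a conjugation-invariant submonoid $P$ of $\Gamma_0$, Zariski dense in $G$, with $\cK(\Gamma_0,P)\ne\{0\}$.
\end{theorem}

We construct an increasing harmonic function in Subsection~\ref{subsec:construct}, and rescale it to obtain a uniform bound in Subsection~\ref{subsec:rescale}.

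Let $P$ be the monoid generated by the conjugates of the given element.
By Theorem~\ref{thm:known}(1), the group $\Gamma_0$ generated by $P$ has finite index.
We rename it $\Gamma$, and take $X$, $S$ and $\Lambda$ for this lattice.
The Zariski closure of a subsemigroup is a group, so $P$ is Zariski dense by the Borel density theorem.
As in Lemma~\ref{lem:equiv}, the rule $\gamma\le\gamma'\iff\gamma'\gamma^{-1}\in P$ defines a bi-invariant partial order on $\Gamma$.

\subsection{An increasing harmonic function}\label{subsec:construct}

\begin{lemma}\label{lem:cocycle}
There are $p\in P$, a $\Gamma$--invariant conull Borel set $Y\subset G/B$, and a Borel function $c\colon\Gamma\times Y\to\R$ such that
\begin{gather*}
c(\gamma\gamma',\xi)=c(\gamma,\gamma'\xi)+c(\gamma',\xi),\qquad |c(\gamma,\xi)|\le|\gamma|_S,\\
c(p,\xi)=1,\qquad c(q,\xi)\ge0\quad(q\in P).
\end{gather*}
\end{lemma}

\begin{proof}
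Since $P$ is conjugation-invariant and generates $\Gamma$, we have $\Gamma=PP^{-1}$.
So each $s\in S$ satisfies $s\le p_s$ for some $p_s\in P$.
Let $p$ be the product of the $p_s$.
As $S$ is symmetric, $p^{-1}\le s\le p$ for all $s\in S$.
Hence $p>1$, and
\[
p^{-|\gamma|_S}\le\gamma\le p^{|\gamma|_S}\qquad(\gamma\in\Gamma).
\]

Let $\cZ$ be the set of non-decreasing functions $z\colon(\Gamma,\le)\to\R$ with $z(1)=0$ and $z(p\gamma)=z(\gamma)+1$ for all $\gamma$.
It contains $\gamma\mapsto\min\{n\in\mathbb{Z}:\gamma\le p^n\}$, the function behind the relative growth of Eliashberg and Polterovich \cite{EP}.
Each $z\in\cZ$ satisfies $|z(\gamma)|\le|\gamma|_S$, so $\cZ$ is a compact convex subset of $\R^\Gamma$.
The formula $(\gamma'z)(\gamma)=z(\gamma\gamma')-z(\gamma')$ defines an action of $\Gamma$ on $\cZ$ by affine homeomorphisms.
Take an equivariant map $\xi\mapsto z_\xi$ from Theorem~\ref{thm:known}(5), and put $c(\gamma,\xi)=z_\xi(\gamma)$.
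\end{proof}

\begin{lemma}\label{lem:phi}
There are a $P$--increasing harmonic function $\varphi$, with some drift $\chi$, and a function $u\in L^2(X)$ such that
\begin{enumerate}
\item $\varphi(pg)=\varphi(g)+1$ and $|\varphi(\gamma g)-\varphi(g)|\le|\gamma|_S$ for all $g\in G$ and $\gamma\in\Gamma$\textup{;}
\item $|\varphi(g)|\le\Lambda(|g|+1)+|u(g)|$ for almost every $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $g\in G$ with $gB\in Y$, put
\[
F(g)=\inf_{\gamma\in\Gamma}\bigl(\Lambda|\gamma^{-1}g|-c(\gamma^{-1},gB)\bigr).
\]
Theorem~\ref{thm:known}(2) gives $|F(g)|\le\Lambda(|g|+1)$.
The cocycle identity and the triangle inequality give
\[
F(\gamma g)=F(g)+c(\gamma,gB),\qquad |F(gb)-F(g)|\le\Lambda|b|\qquad(\gamma\in\Gamma,\ b\in B).
\]
Hence $D(\Gamma g,b)=F(gb)-F(g)$ is well defined, and $D(x,bb')=D(x,b)+D(xb,b')$.
So $\chi(b)=\int_XD(x,b)\,dx$ is a homomorphism $B\to\R$.
It is continuous, because $|\chi(b)|\le\Lambda|b|$.

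The average $\bar F(g)=\int_KF(gk)\,dk$ is defined for every $g$, and
\begin{equation}\label{eq:Fbar}
\bar F(\gamma g)-\bar F(g)=\int c(\gamma,\xi)\,d(g\nu)(\xi).
\end{equation}
For $h\in G$ and $k'\in K$, let $b(hk')\in AN$ be determined by $hk'\in Kb(hk')$.
Then $|b(hk')|=|h|$, and
\[
J_h(g):=\cA_h\bar F(g)-\bar F(g)=\int_K\int_KD\bigl(\Gamma gk,b(hk')\bigr)\,dk\,dk'.
\]
Thus $J_h$ is a function on $X$, bounded by $\Lambda|h|$, with mean $\ell_\chi(h)$.
Likewise $J=\cA\bar F-\bar F$ is a bounded function on $X$ with mean $\lambda_\chi$.

By Theorem~\ref{thm:known}(4), the series $u=\sum_{j\ge0}\cA^j(J-\lambda_\chi)$ converges in $L^2(X)$.
We have $\cA(\bar F+u)=\bar F+u+\lambda_\chi$ almost everywhere.
So $\bar F+u$ agrees almost everywhere with the continuous right $K$--invariant function
\[
\varphi=\cA(\bar F+u)-\lambda_\chi,
\]
and $\cA\varphi=\varphi+\lambda_\chi$.
The function $\cA_h\varphi-\varphi=J_h+\cA_hu-u$ belongs to $L^2(X)$ and has mean $\ell_\chi(h)$.
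It is fixed by $\cA$, since $\cA$ commutes with $\cA_h$.
By Theorem~\ref{thm:known}(4), it is constant.
Hence $\varphi$ is harmonic with drift $\chi$.

Since $u$ is $\Gamma$--invariant, (\ref{eq:Fbar}) holds for $\varphi$ almost everywhere.
By Lemma~\ref{lem:cocycle} and continuity, $\varphi$ is $P$--increasing and satisfies (1).
The bound on $F$ gives (2).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:exist}}\label{subsec:rescale}

Lemma~\ref{lem:phi} controls the increments of $\varphi$ under left multiplication, whereas the definition of $\cK(\Gamma,P)$ requires control under right multiplication.
We obtain it by recentering where a weighted oscillation is maximal, as in Brody's reparametrization lemma \cite{Br}.

Choose $R\ge1$ so that the compact set $\Omega=\{g:|g|\le R\}$ contains $S$.
For a continuous function $\psi$ on $G$ and $\gamma\in\Gamma$, put
\[
\osc(\psi,\gamma)=\max_{g\in\Omega}|\psi(\gamma g)-\psi(\gamma)|.
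\]
By Lemma~\ref{lem:phi}(1), $\osc(\varphi,\gamma)\le\osc(\varphi,1)+2|\gamma|_S$.
These numbers are not all zero, because $\varphi(p)\ne\varphi(1)$.
So, for $0<\varepsilon\le1$, the function $e^{-\varepsilon|\gamma|_S}\osc(\varphi,\gamma)$ has a positive maximum, attained at some $\gamma_\varepsilon\in\Gamma$.
Put
\[
\varphi_\varepsilon(g)=\frac{\varphi(\gamma_\varepsilon g)-\varphi(\gamma_\varepsilon)}{\osc(\varphi,\gamma_\varepsilon)}.
\]
This function is harmonic.
It is $P$--increasing, because $\gamma_\varepsilon$ normalizes $P$.
The denominator is at least $\max_\gamma e^{-|\gamma|_S}\osc(\varphi,\gamma)$.
Hence the drifts of the $\varphi_\varepsilon$, and the constants $\lambda_\varepsilon=\cA\varphi_\varepsilon-\varphi_\varepsilon$, are bounded independently of $\varepsilon$.
The choice of $\gamma_\varepsilon$ gives
\begin{equation}\label{eq:osc}
\varphi_\varepsilon(1)=0,\qquad\osc(\varphi_\varepsilon,1)=1,\qquad\osc(\varphi_\varepsilon,\gamma)\le e^{\varepsilon|\gamma|_S}.
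\end{equation}

The next lemma extends this bound into the cusps.
If $X$ is compact, it is immediate with $W$ constant, provided $R$ was chosen so that $\Gamma\Omega=G$.

\begin{lemma}\label{lem:cusp}
There are $\varepsilon_0>0$ and $W\in L^2(X)$, with $W\ge1$, which have the following property.
Let $0<\varepsilon\le\varepsilon_0$.
For almost every $g\in G$, if $\gamma\in\Gamma$ minimizes $|\gamma^{-1}g|$, then
\[
|\gamma^{-1}g|\le W(g),\qquad|\varphi_\varepsilon(g)-\varphi_\varepsilon(\gamma)|\le e^{\varepsilon|\gamma|_S}W(g).
\]
\end{lemma}

\begin{proof}
Let $E\subset X$ be the complement of the image of $\Omega$, so that $\mathrm{vol}(E)<1$.
Consider the operator $Q=1_E\,\cA\,1_E$ on $L^2(X)$.
If $f$ is supported on $E$, then
\[
\|\cA f\|^2\le\rho_0^2\|f\|^2+(1-\rho_0^2)\langle f,1\rangle^2\le\bigl(\rho_0^2+(1-\rho_0^2)\mathrm{vol}(E)\bigr)\|f\|^2.
\]
Thus $\|Q\|<1$.
Choose $\sigma>0$ with $e^\sigma\|Q\|<1$, and put $\varepsilon_0=\min\{1,\sigma/(4\Lambda)\}$.

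Consider the random walk $g_j=gh_1\cdots h_j$, where the $h_i$ are independent with density $\kappa$.
Let $t\ge0$ be the first time at which it lies in $\Gamma\Omega$.
The probability that $t>j$ is $(Q^j1_E)(g)$.
Hence
\[
W_0(g):=\mathbb{E}[e^{\sigma t}]\le1+\sum_{j\ge0}e^{\sigma(j+1)}(Q^j1_E)(g)
\]
belongs to $L^2(X)$.
In particular, for almost every $g$, the time $t$ is almost surely finite.

By Lemma~\ref{lem:phi}(2), there is a constant $C_\varepsilon$ such that, for $j\ge1$,
\[
\mathbb{E}\bigl[|\varphi_\varepsilon(g_j)|\,1_{\{t>j\}}\bigr]\le C_\varepsilon\bigl((1+|g|+j)(Q^j1_E)(g)+(Q^j|u|)(g)\bigr).
\]
The $L^2$--norms of $jQ^j1_E$ and $Q^j|u|$ are summable, so the right side tends to $0$ for almost every $g$.
The process $\varphi_\varepsilon(g_j)-j\lambda_\varepsilon$ is a martingale.
Stopping it at $\min\{t,j\}$ and letting $j\to\infty$, we obtain
\begin{equation}\label{eq:stop}
|\varphi_\varepsilon(g)-\varphi_\varepsilon(\gamma)|\le\mathbb{E}\bigl[|\varphi_\varepsilon(g_t)-\varphi_\varepsilon(\gamma)|\bigr]+|\lambda_\varepsilon|\,\mathbb{E}[t]
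\end{equation}
for almost every $g$.

Suppose that $g_t\in\gamma'\Omega$ with $\gamma'\in\Gamma$.
Then $|\gamma^{-1}g|\le|\gamma'^{-1}g|\le t+R$.
So $n=|\gamma^{-1}\gamma'|_S$ is at most $\Lambda(2t+2R+1)$.
Apply (\ref{eq:osc}) along a path of length $n$ from $\gamma$ to $\gamma'$ in the Cayley graph, and once more at $\gamma'$.
This gives
\[
|\varphi_\varepsilon(g_t)-\varphi_\varepsilon(\gamma)|\le(n+1)e^{\varepsilon(|\gamma|_S+n)}\le Ce^{\varepsilon|\gamma|_S}e^{\sigma t},
\]
where $C$ depends only on $\Lambda$, $R$ and $\sigma$.
By (\ref{eq:stop}), a sufficiently large multiple $W$ of $W_0$ satisfies both inequalities.
\end{proof}

By (\ref{eq:osc}) and Lemma~\ref{lem:cusp}, the functions $\varphi_\varepsilon$ $(\varepsilon\le\varepsilon_0)$ are bounded in $L^2$ on each compact subset of $G$.
Since $\varphi_\varepsilon=\cA\varphi_\varepsilon-\lambda_\varepsilon$, they are uniformly bounded and equicontinuous on compact sets.
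Choose a sequence $\varepsilon\to0$ along which they converge locally uniformly and their drifts converge.
The limit $\psi$ is harmonic and $P$--increasing.
It is not constant, because $\osc(\psi,1)=1$.

We also have $\osc(\psi,\gamma)\le1$ for all $\gamma$.
Hence
\[
|\psi(\gamma')-\psi(\gamma)|\le|\gamma^{-1}\gamma'|_S\le\Lambda(|\gamma^{-1}\gamma'|+1)\qquad(\gamma,\gamma'\in\Gamma).
\]
By Lemma~\ref{lem:cusp}, for almost every $g$ there is $\gamma\in\Gamma$ such that $|\gamma^{-1}g|$ and $|\psi(g)-\psi(\gamma)|$ are both at most $W(g)$.
So there is a constant $C$ with
\begin{equation}\label{eq:Lip}
|\psi(g')-\psi(g)|\le C\bigl(W(g)+W(g')+|g^{-1}g'|\bigr)
\end{equation}
for all $g,g'$ outside a $\Gamma$--invariant null set.

Choose a Borel section $x\mapsto g_x$ of $G\to X$, and put $\Phi_x(h)=\psi(g_xh)-\psi(g_x)$.
This function is harmonic, non-zero and $P_x$--increasing.
For every $g\in G$, (\ref{eq:Lip}) and the invariance of $dx$ give
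\begin{align*}
\|\Phi\cdot g\|^2&=\int_G\int_X|\psi(g_xgh)-\psi(g_xg)|^2\,dx\;e^{-r|h|}\,dh\\
&\le C^2\int_G\bigl(2\|W\|_{L^2(X)}+|h|\bigr)^2e^{-r|h|}\,dh.
\end{align*}
The last integral is finite and independent of $g$.
Hence $\Phi$ is a non-zero element of $\cK(\Gamma,P)$.
This proves Theorem~\ref{thm:exist}, and with it Theorem~\ref{thm:main}.

\begin{proof}[Proof of Corollary~\ref{cor:semigroup}]
We now allow $G$ to have finite center.
Part (1) follows from Theorem~\ref{thm:main} and Lemma~\ref{lem:equiv}.
So does (2), since a normal subgroup of $\Gamma$ is either central in $G$ or of finite index \cite{Ma}.
In (3), the elements $\gamma$ with $\gamma y\ge y$ for all $y$ form a conjugation-invariant submonoid, which is a group by (2).
So such an element also satisfies $\gamma^{-1}y\ge y$, and hence $\gamma y=y$.
\end{proof}

\section{Other lattices}\label{sec:other}

In this section we show that Theorem~\ref{thm:main} fails without its assumptions on the rank, the center and irreducibility.

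\begin{proof}[Proof of Corollary~\ref{cor:rank}]
By Theorem~\ref{thm:main}, we only have to consider the case where $G$ has rank one.
Then $\Gamma$ acts properly and non-elementarily on the Gromov hyperbolic space $G/K$.
So it has a non-zero homogeneous quasimorphism $f$ \cite{F}.
Let $d$ be the defect of $f$, and choose $\gamma$ with $f(\gamma)>d$.
Since $f$ is conjugation-invariant, its value on a product of $n$ conjugates of $\gamma$ is at least $nf(\gamma)-(n-1)d>0$.
Hence $\gamma$ is not a generalized torsion element.
\end{proof}

\begin{remark}
\begin{itemize}
\item[(1)]
The same computation shows that Theorem~\ref{thm:main} implies the vanishing of homogeneous quasimorphisms on higher rank lattices, due to Burger and Monod \cite{BM1,BM2}.
Their theorem was not used above.
\item[(2)]
The center must be finite.
The inverse image of $\mathrm{Sp}(2n,\mathbb{Z})$ in the universal cover of $\mathrm{Sp}(2n,\R)$ carries the Maslov quasimorphism, which is unbounded on the center.
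Irreducibility is also needed, since a product of two closed orientable hyperbolic surface groups maps onto $\mathbb{Z}$.
\item[(3)]
Unlike the explicit identities of \cite{MT}, our argument gives no bound for the number of conjugates of $\gamma$ needed to express the identity.
\end{itemize}
\end{remark}

\begin{thebibliography}{99}

\bibitem{AM}
N. Avni and C. Meiri,
\textit{Conjugacy width in uniform higher rank arithmetic groups of orthogonal type},
preprint.

\bibitem{BS}
E. P. van den Ban and H. Schlichtkrull,
\textit{Asymptotic expansions and boundary values of eigenfunctions on Riemannian symmetric spaces},
J. Reine Angew. Math. \textbf{380} (1987), 108--165.

\bibitem{BC}
B. Bekka and Y. Cornulier,
\textit{A spectral gap property for subgroups of finite covolume in Lie groups},
Colloq. Math. \textbf{118} (2010), 175--182.

\bibitem{BHV}
B. Bekka, P. de la Harpe and A. Valette,
\textit{Kazhdan's property (T)},
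Cambridge University Press, 2008.

\bibitem{BQ}
Y. Benoist and J.-F. Quint,
\textit{Random walks on reductive groups},
Springer, 2016.

\bibitem{Br}
R. Brody,
\textit{Compact manifolds and hyperbolicity},
Trans. Amer. Math. Soc. \textbf{235} (1978), 213--219.

\bibitem{BM1}
M. Burger and N. Monod,
\textit{Bounded cohomology of lattices in higher rank Lie groups},
J. Eur. Math. Soc. \textbf{1} (1999), 199--235.

\bibitem{BM2}
M. Burger and N. Monod,
\textit{Continuous bounded cohomology and applications to rigidity theory},
Geom. Funct. Anal. \textbf{12} (2002), 219--280.

\bibitem{DH}
B. Deroin and S. Hurtado,
\textit{Non left-orderability of lattices in higher rank semi-simple Lie groups},
arXiv:2008.10687.

\bibitem{EP}
Y. Eliashberg and L. Polterovich,
\textit{Partially ordered groups and geometry of contact transformations},
Geom. Funct. Anal. \textbf{10} (2000), 1448--1476.

\bibitem{F}
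K. Fujiwara,
\textit{The second bounded cohomology of a group acting on a Gromov-hyperbolic space},
Proc. London Math. Soc. \textbf{76} (1998), 70--94.

\bibitem{LMR}
A. Lubotzky, S. Mozes and M. S. Raghunathan,
\textit{The word and Riemannian metrics on lattices of semisimple groups},
Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{91} (2000), 5--53.

\bibitem{Ma}
G. A. Margulis,
\textit{Discrete subgroups of semisimple Lie groups},
Springer, 1991.

\bibitem{Mo}
D. W. Morris,
\textit{Survey of invariant orders on arithmetic groups},
lecture slides, Chile, September 2014,
\texttt{deductivepress.ca/dmorris/talks/invt-order-chile.pdf}.

\bibitem{MT}
K. Motegi and M. Teragaito,
\textit{Generalized torsion elements and bi-orderability of $3$--manifold groups},
Canad. Math. Bull. \textbf{60} (2017), 830--844.

\bibitem{OS}
T. Oshima and J. Sekiguchi,
\textit{Eigenspaces of invariant differential operators on an affine symmetric space},
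Invent. Math. \textbf{57} (1980), 1--81.

\bibitem{W}
D. Witte,
\textit{Products of similar matrices},
Proc. Amer. Math. Soc. \textbf{126} (1998), 1005--1015.

\bibitem{Z}
R. J. Zimmer,
\textit{Ergodic theory and semisimple groups},
Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
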